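\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\para}[1]{\smallskip\noindent\textbf{#1.}\;}
\newcommand{\cL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\TV}{\operatorname{TV}}

\begin{document}

\title[Nested Logit Choice and Layered Graph Traversal]
{Nested Logit Choice, Delayed Scores,\\ and Unweighted Layered Graph Traversal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an agent who must cross an unweighted graph that is revealed one layer at a time, with at most $w$ nodes per layer. The randomized competitive ratio of this problem was known to lie between $\Omega(\log w)$ and $O(\log^2 w)$. We show that it is $\Theta(\log w\log\log w)$, so neither bound was tight. The upper bound is attained by a nested logit rule that treats nodes as similar when they have a recent common ancestor. Its temperatures grow slightly sublinearly with the age of a decision, and older decisions use older scores. The lower bound comes from a deletion game on a hierarchy with about $\log\log w$ scales, which can be replayed indefinitely within width $w$.
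\end{abstract}

\maketitle

\section{Introduction}

In the layered graph traversal problem of \citet{PY91}, an agent walks from a source to a target in a graph that it does not know. The graph is divided into layers, and each layer comes into view when the agent reaches the preceding one. Any route may turn out to be a dead end, so the agent must sometimes backtrack. Its performance is measured by the \emph{competitive ratio} between the distance it walks and the length of a shortest path, as a function of the largest size $w$ of a layer.

When edges have arbitrary lengths, this ratio is known up to constant factors. It is $\Theta(2^w)$ for deterministic agents \citep{FFK98,CT26} and $\Theta(w^2)$ for randomized ones \citep{BCR22,BCR23}. The case of unit lengths behaves very differently. The deterministic ratio is linear in $w$. For randomized agents, \citet{CM24} obtained $O(\sqrt w)$, and \citet{BCC25} then proved an upper bound of $O(\log^2 w)$ and a lower bound of $\Omega(\log w)$. To our knowledge these are the best bounds available, which leaves the following question:
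\begin{quote}
\centering\itshape
What is the randomized competitive ratio\\ of unweighted layered graph traversal?
\end{quote}

\para{Our contributions}
We prove that the answer is $\Theta(\log w\log\log w)$.

Our starting point is the analysis of nested logit choice by \citet{MS24}. Their setting is a population game whose actions are grouped into nested similarity classes. Each class has a score, defined as a softmax of the scores of its subclasses. They show that the resulting rule maximizes a nested entropy, and that the score of a class changes at the mean payoff of its members. Hence a quantity defined across all levels of the hierarchy can be tracked through a single score at the root.

A layered graph carries such a hierarchy, given by common ancestry. We prove a finite-difference form of the above principle (Proposition~\ref{prop:stab}): when nodes die or temperatures rise, the choice probabilities at any level move by at most the change in the root score, divided by the temperature of that level. Summing this estimate over all scales would lose a factor that grows with the length of the graph. We remove that factor by delaying the scores used at large scales and by making the temperatures slightly sublinear. This gives the upper bound (Theorem~\ref{thm:upper}).

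After these modifications, each scale interacts with about $\log\log w$ others. Our second result (Theorem~\ref{thm:lower}) shows that every randomized agent pays for this interaction, even on trees.

\para{Related work on entropic regularization}
The closest earlier work is that of \citet{BCC25}. Their agent maximizes the sum of the entropies of its ancestors' distributions. In the terminology used here, this is nested logit choice with temperature equal to age and no delay. They also use the optimal value as a potential, as we do. Conditional entropies on trees were used for metrical task systems by \citet{CL22}, following \citet{BCLL21}, and the observation that well-separated scales can be treated independently goes back to \citet{BBBT97}. The nested logit rule itself is due to \citet{BA73} and \citet{McF78}, and \citet{MMRZ22} applied it to bandits. For the related problem of exploring a tree with $k$ agents, \citet{CM26} recently obtained the ratio $O(\log^2k)$ with a power regularizer.

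Our lower bound borrows two devices from \citet{BCR23}. One is to advance two copies of an instance according to coin flips and keep the copy that lags. The other is to let the agent abandon a copy for a fee. Their construction lengthens some branches while others wait, which is impossible with unit lengths. We instead create branches ahead of time and apply the two devices to deletions only.

\section{Preliminaries}

\subsection{Layered graphs}
Let $G$ be a connected unweighted graph with a source node. The \emph{layer} $\cL_t$ is the set of nodes at distance $t$ from the source, and $G$ has \emph{width} at most $w$ if $|\cL_t|\le w$ for all $t$. The agent starts at the source. When it first reaches $\cL_{t-1}$, it learns $\cL_t$ and the edges between the two layers. It pays one unit per edge traversed, and it must reach a target in some layer $\cL_N$, with $N$ unknown.

The graph is fixed independently of the agent's random choices. We write $c(w)$ for the infimum of all $c$ such that some randomized agent has expected cost at most $cN$ on every instance of width at most $w$.

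\subsection{Trees and distributions}
The agent can assign to each newly revealed node $v\in\cL_t$ a neighbor $p(v)\in\cL_{t-1}$ as its parent, and then use parent edges only. For upper bounds we may therefore assume that $G$ is a tree. Moving from any node of $\cL_N$ to the target costs at most $2N$, so it suffices to reach $\cL_N$. For notational convenience, we attach an infinite path above the source, so that $\cL_t$ is a single node for every $t\le0$.

A node is \emph{alive at time $t$} if it is an ancestor of a node of $\cL_t$, where each node counts as its own ancestor. For a distribution $y$ on $\cL_t$, let $y_v$ be the mass of the descendants of $v$, and set
\[
H_a(y)=\sum_{v\in\cL_a}y_v\ln\frac{y_{p(v)}}{y_v},\qquad a\le t.
\]
This is the entropy of the ancestor in $\cL_a$, given the ancestor in $\cL_{a-1}$. The chain rule gives
\begin{equation}\label{eq:chain}
\sum_{a\le t}H_a(y)\le\ln|\cL_t|.
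\end{equation}
We write $\TV_a(y,y')=\frac12\sum_{v\in\cL_a}|y_v-y'_v|$.

An agent can be specified by distributions $z_t$ on $\cL_t$, each depending only on the layers up to $t$. It moves according to an optimal coupling of $z_{t-1}$ and $z_t$, so the expected cost of step $t$ is the transport distance between them.

\subsection{Nested logit choice}
Fix $s\le t$ and nonincreasing \emph{temperatures} $\mu_a$, positive for $a\le s$ and zero for $a>s$. Consider only the nodes alive at time $t$. Nodes in layers $s,\dots,t$ have \emph{score} $\Phi_v=0$. For $a\le s$, a node $u\in\cL_{a-1}$ and its alive children $c$, set
\begin{equation}\label{eq:NLC}\tag{NLC}
\Phi_u=\mu_a\ln\sum_c e^{\Phi_c/\mu_a},
\qquad
\pi_c=e^{(\Phi_c-\Phi_u)/\mu_a}.
\end{equation}
Multiplying the conditional probabilities $\pi_c$ along paths defines a distribution $x$ on each layer $a\le s$. The following representation is the one in \citet[Theorem~3 and Appendix~B]{MS24}.

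\begin{lemma}\label{lem:var}
For every alive $u\in\cL_b$,
\[
\Phi_u=\max\Big\{\sum_{a=b+1}^t\mu_aH_a(y): y\text{ is a distribution on }\cL_t,\ y_u=1\Big\}.
\]
The maximum is attained by any $y$ that follows \eqref{eq:NLC} from $u$ down to layer $s$.
\end{lemma}

\begin{proof}
The Gibbs variational principle states that
\begin{equation}\label{eq:gibbs}
\mu\ln\sum_ce^{\Phi_c/\mu}=\max_q\sum_cq_c(\Phi_c-\mu\ln q_c),
\end{equation}
where $q$ ranges over probability vectors and the maximizer is $q_c\propto e^{\Phi_c/\mu}$. The claim follows by backward induction on $b$.
\end{proof}

\section{The algorithm: Choice driven by ancestry}

Throughout, $w$ exceeds a sufficiently large absolute constant. This entails no loss, since $w$ is only an upper bound on the width. We set
\[
m=\lceil3\log_2\ln w\rceil,\qquad \gamma=1/m,\qquad
\mu(h)=\max\{h,0\}^{1-\gamma}.
\]

\subsection{Snapshots}
For $s\le t$, the \emph{rule $(s,t)$} is \eqref{eq:NLC} on the nodes alive at time $t$, with temperatures
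\[
\mu_a=\mu(s-a+1).
\]
We call $s$ its \emph{snapshot}. We write $x^{s,t}$ for its distribution and $\Phi(s,t)$ for the score of the source. The rule $(s,t)$ ignores the branching below layer $s$, except that it discards the nodes of $\cL_s$ that have no descendant in $\cL_t$.

Snapshots are taken on randomly shifted dyadic grids. Draw independent fair bits $\sigma_0,\sigma_1,\dotsc$, and for $j\ge0$ let
\[
G_j=\Big\{t\in\mathbb Z: t\equiv\sum_{l<j}\sigma_l2^l\pmod{2^j}\Big\},
\qquad s_j(t)=\max\{s\in G_j:s\le t\}.
\]
Then $\mathbb Z=G_0\supset G_1\supset\dotsb$, and each integer lies in $G_j$ with probability $2^{-j}$.

\subsection{Delayed nested logit choice}
At time $t$, define $b_0(t)=t$ and $b_i(t)=s_i(t)-2^i$ for $i\ge1$. Thus $2^i\le t-b_i(t)<2^{i+1}$ for $i\ge1$. \emph{Block $i$} consists of the layers $a$ with $b_{i+1}(t)<a\le b_i(t)$. Its \emph{delay index} is $j(i)=\max\{i-m,0\}$.

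The agent's distribution $z_t$ is obtained by descending from the source as follows:
\begin{equation}\label{eq:DNL}\tag{DNL}
\text{in block $i$, use the conditional probabilities of the rule }(s_{j(i)}(t),t).
\end{equation}
This is well defined, because every layer $a$ of block $i$ satisfies
\begin{equation}\label{eq:height}
s_{j(i)}(t)-a+1\ge2^{i-1}.
\end{equation}
For $i=0$ the left side is at least $1$. For $i\ge1$ it is at least $2^i-2^{j(i)}$, and $j(i)\le i-1$.

\begin{remark}
With $\gamma=0$ and the rule $(t,t)$ in every block, one recovers the agent of \citet{BCC25}.
\end{remark}

\begin{remark}
The delay in block $i$ is less than $2^{i-m}$, a fraction $(\ln w)^{-3}$ of the block's age. It is short enough to leave the choice probabilities almost unchanged. It also keeps the block from reacting to branches that appear and die between two snapshots.
\end{remark}

\section{Competitive analysis}

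\subsection{Statement of results and discussion}
Our main results are the following.

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that, on every graph of width at most $w$ and for every $N$, the agent \eqref{eq:DNL} reaches $\cL_N$ at expected cost at most
\[
2N+Cm\sum_{t=1}^N\ln|\cL_t|=O(N\log w\log\log w).
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. For all large $w$, there are arbitrarily large $N$ and distributions over trees of width at most $w$, with target in $\cL_N$, on which every agent has expected cost at least $cN\log w\log\log w$.
\end{theorem}

\begin{corollary}
The randomized competitive ratio of unweighted layered graph traversal is $c(w)=\Theta(\log w\log\log w)$.
\end{corollary}

Since $N$ is arbitrarily large in Theorem~\ref{thm:lower}, an additive constant in the definition of $c(w)$ would not affect the conclusion.

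\begin{remark}
The agent need not know $w$. It can use the value of $m$ given by the largest layer seen so far, and jump to a fresh sample whenever $m$ increases. Each jump costs at most $2N$. By Theorem~\ref{thm:upper}, the period with parameter $m'$ costs $O(m'2^{m'/3}N)$. The sum over $m'\le m$ is again $O(N\log w\log\log w)$.
\end{remark}

\subsection{Proof outline}
The proof of Theorem~\ref{thm:upper} rests on one estimate, which covers both the death of nodes and the arrival of new layers.

\begin{proposition}\label{prop:stab}
Let $s\le s'\le t'\le t$. Then, for every $a\le s$,
\[
\TV_a\big(x^{s,t},x^{s',t'}\big)\le\frac{\Phi(s',t')-\Phi(s,t)}{\mu(s'-a+1)}.
\]
\end{proposition}

\begin{proof}
Use primes for the rule $(s',t')$. It has at least as many alive nodes in each layer up to $t'$, and temperatures that are at least as high. By Lemma~\ref{lem:var}, $d_v=\Phi'_v-\Phi_v\ge0$ for every node $v$ in these layers that is alive at time $t$. Let $d=\Phi(s',t')-\Phi(s,t)$. We may assume $a\ge1$, since otherwise the left side vanishes.

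Let $u\in\cL_{b-1}$ with $1\le b\le s$. Taking $q=\pi$ in \eqref{eq:gibbs} and using $\mu'_b\ge\mu_b$ gives
\[
\Phi'_u\ge\sum_c\pi_c(\Phi_c+d_c-\mu_b\ln\pi_c)=\Phi_u+\sum_c\pi_cd_c.
\]
So the score increment of a class is at least the mean increment of its subclasses. By induction,
\begin{equation}\label{eq:mean}
\sum_{v\in\cL_b}x_vd_v\le d\qquad\text{for }0\le b\le s.
\end{equation}

Next, since $\Phi_c\le\Phi_u$ and $\mu'_b\ge\mu_b$,
\[
\ln\pi'_c=\frac{\Phi_c-\Phi_u}{\mu'_b}+\frac{d_c-d_u}{\mu'_b}\ge\ln\pi_c+\frac{d_c-d_u}{\mu'_b}.
\]
Put $\kappa_1=1/\mu'_1$ and $\kappa_b=1/\mu'_b-1/\mu'_{b-1}\ge0$ for $2\le b\le a$. Summing by parts along the path $v_0,\dots,v_a=v$ from the source yields
\[
\ln\frac{x'_v}{x_v}\ge\frac{d_v}{\mu'_a}-\sum_{b=1}^a\kappa_bd_{v_{b-1}}\ge-\sum_{b=1}^a\kappa_bd_{v_{b-1}}.
\]
Hence $(x_v-x'_v)_+\le x_v\sum_b\kappa_bd_{v_{b-1}}$. Summing over $v\in\cL_a$ and applying \eqref{eq:mean}, we obtain $\TV_a(x,x')\le d\sum_b\kappa_b=d/\mu'_a$.
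\end{proof}

Here is how the proposition is used. A change of decision in block $i$ costs $O(2^i)$, and the temperature there is of order $2^{i(1-\gamma)}$. So block $i$ pays about $2^{\gamma i}$ times the variation of the root score of its rule. The total decrease of that score is at most its total increase, and increases occur only at snapshots.

One unit of entropy at age $h$ raises the score at rate about $h^{-\gamma}$, provided that $h$ exceeds the delay $2^{j(i)}$. It therefore costs block $i$ about $(2^i/h)^\gamma$ per step. The blocks with $2^i\le h$ contribute $O(1/\gamma)$ in total. The blocks with $h<2^i\le2^mh$ contribute $O(m2^{\gamma m})$, and the delay makes the remaining contributions decay geometrically. With $\gamma=1/m$ the sum is $O(m)$, and there are at most $\ln w$ units of entropy.

This sketch ignores the fact that different blocks use different rules. The full proof is in Appendix~\ref{app:upper}.

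\section{Links with deletion games}\label{sec:deletion}

We derive Theorem~\ref{thm:lower} from a static problem. In this section and in Appendix~\ref{app:lower}, $m$ is a free integer parameter.

Consider a set of \emph{bits}, each with a \emph{level} in $\{0,\dots,m\}$. A \emph{point} assigns a value to every bit. The distance between two distinct points is
\[
\operatorname{dist}(\xi,\xi')=\max\{2^i:\xi\text{ and }\xi'\text{ differ in a bit of level }i\}.
\]
In the \emph{deletion game}, sets of points are removed one after another, always leaving at least one point. After seeing each deletion, the agent must move to a remaining point, or stay at its own if it remains, and it pays the distance moved.

\begin{proposition}\label{prop:burst}
For all large $m$, there are integers $\rho_0,\dots,\rho_m$ with
\begin{equation}\label{eq:budget}
\sum_{i=0}^m2^i\rho_i\le257\cdot\frac{4^m}{m}
\end{equation}
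such that the following holds when there are $\rho_i$ bits of level $i$. Some random sequence of at most $10^m$ deletions forces every agent, from any starting point, to pay at least $4^m/4$ in expectation.
\end{proposition}

The proof is in Appendix~\ref{app:lower}. The left side of \eqref{eq:budget} is the quantity that controls the width: to acquire weight $2^i$, a bit must be created $2^i$ periods before it is used.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a large integer $M$. Divide the layers into $2^m+M$ periods of $\Lambda=10^m+2$ layers each. In each period $k>2^m$ we play an independent copy of the game of Proposition~\ref{prop:burst}, called game $k$. Its bits of level $i$ are created in the first layer of period $k-2^i$.

A node is a layer index together with an assignment of all bits created so far. Its parent is its restriction to the bits of the previous layer. The layers of period $k$ are built as follows.
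\begin{enumerate}
\item In the first layer, every node of the previous layer is extended in all possible ways to the new bits.
\item Each of the next $10^m$ layers performs one deletion of game $k$, if there is one left. A node has one child if its restriction to the bits of game $k$ survives, and none otherwise.
\item The last layer keeps a single surviving assignment of the bits of game $k$.
\end{enumerate}
In the first $2^m$ periods, steps (2) and (3) just give each node one child. Finally, we append a target below one node of the last layer, so that $N=(2^m+M)\Lambda+1$.

Within a period, the nodes of a layer differ only in bits of unfinished games. At level $i$, at most $2^i+1$ such games have bits that are already created. By \eqref{eq:budget}, the width is at most $2^{514\cdot4^m/m}$.

Let $v_t$ be the first node of $\cL_t$ that the agent visits. It is chosen before $\cL_{t+1}$ is revealed, and the agent's cost is at least the sum of the distances between consecutive $v_t$. If two nodes in period $k$ differ in a level-$i$ bit of game $k$, their last common ancestor precedes period $k-2^i$. Their distance is then at least $2^i\Lambda$. So the restrictions of the $v_t$ to the bits of game $k$ define an agent for that game, and the expected cost in period $k$ is at least $\Lambda4^m/4$. For $M\ge2^m+1$, the total is at least $N4^m/8$.

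Given $w$, choose the largest $m$ with $514\cdot4^m/m\le\log_2w$. Then $m=\Theta(\log\log w)$ and $4^m\ge m\log_2w/2056$, which proves the theorem.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

We first show that a short delay has little effect on the conditional probabilities.

\begin{lemma}\label{lem:close}
Let $a\le s'\le s\le t$, and let $\pi'$ and $\pi$ be the conditional probabilities of the rules $(s',t)$ and $(s,t)$. If
\[
\delta\ge2\ln w\cdot\frac{\mu(s-s')}{\mu(s'-a+1)},
\]
then $\pi'_c\le\pi_c^{1-\delta}$ for every alive $c\in\cL_a$.
\end{lemma}

\begin{proof}
Since $\mu(\cdot)$ is nondecreasing and subadditive, $0\le\mu_b-\mu'_b\le\mu(s-s')$ for all $b$. By Lemma~\ref{lem:var} and \eqref{eq:chain}, every alive $c\in\cL_a$ satisfies
\[
0\le\Phi_c-\Phi'_c\le\mu(s-s')\ln w,\qquad 0\le\Phi_c\le\mu_a\ln w.
\]
Consequently,
\[
\frac{\Phi_c}{\mu_a}-\frac{\Phi'_c}{\mu'_a}
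=\frac{\Phi_c-\Phi'_c}{\mu'_a}-\frac{\Phi_c}{\mu_a}\cdot\frac{\mu_a-\mu'_a}{\mu'_a}
\in\Big[-\frac\delta2,\frac\delta2\Big].
\]
The odds $o=1/\pi_c-1$ and $o'=1/\pi'_c-1$ therefore satisfy $o'\ge e^{-\delta}o$. By concavity, $\ln(1+o')\ge e^{-\delta}\ln(1+o)\ge(1-\delta)\ln(1+o)$, which is the claim.
\end{proof}

In Steps 1--3 we fix the grids and a step from time $t-1$ to time $t$. Unless stated otherwise, blocks and their boundaries $b_i=b_i(t-1)$ are those of time $t-1$.

\para{Step 1: The rule used after the step}
We claim that, on a layer $a$ of block $i$, the distribution $z_t$ uses the rule $(s_{j(i)}(t),t)$.

Let $i'$ be the block containing $a$ at time $t$. If $t$ lies in both $G_{j(i)}$ and $G_{j(i')}$, then both snapshots equal $t$ and the claim holds. Otherwise $t\notin G_{j(k)}$ for some $k\in\{i,i'\}$. Then $k\ge1$, and $t$ lies in neither $G_k$ nor $G_{k+1}$. So block $k$ consists of the same layers at times $t-1$ and $t$, and hence $i=i'$.

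\para{Step 2: A coupling}
For block $i$, write $j=j(i)$, $x=x^{s_j(t-1),t-1}$ and $x'=x^{s_j(t),t}$. For $u\in\cL_{b_{i+1}}$ alive at time $t$, let $\Delta_{i,t}(u)$ be the total variation distance between the laws on $\cL_{b_i}$ given $u$ under $x$ and under $x'$. By Step 1, these are also the conditional laws under $z_{t-1}$ and $z_t$.

Sample paths from $z_{t-1}$ and $z_t$ block by block, starting at the source, and use a maximal coupling for as long as they agree. They agree down to $u$ with probability at most $z_{t-1}(u)$. If they first disagree in block $i$, their endpoints are at distance at most $2(t-1-b_{i+1})+1\le2^{i+3}+1$. If they never disagree, the distance is $1$. The expected cost of the step is thus at most
\begin{equation}\label{eq:step}
1+\sum_{i\ge0}2^{i+3}\sum_uz_{t-1}(u)\,\Delta_{i,t}(u).
\end{equation}

\para{Step 3: Reduction to a single rule}
We compare $z_{t-1}(u)$ with $x_u$. A layer $a\le b_{i+1}$ belongs to a block $i'>i$. If $j(i')=0$, then $z_{t-1}$ and $x$ use the same rule at $a$. Otherwise $j(i')=i'-m$. The snapshot $s'=s_{j(i')}(t-1)$ then precedes $s=s_j(t-1)$ by at most $2^{i'-m}$, and \eqref{eq:height} gives
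\[
\frac{\mu(s-s')}{\mu(s'-a+1)}\le2^{-(m-1)(1-\gamma)}\le2^{2-m}.
\]
So Lemma~\ref{lem:close} applies with $\delta=8/\ln^2w$. Multiplying along the path to $u$, we get
\begin{equation}\label{eq:mass}
z_{t-1}(u)\le x_u^{1-\delta}\le e\,x_u+\theta,\qquad\theta=e^{1-1/\delta}.
\end{equation}
The second inequality follows by distinguishing whether or not $x_u\ge e^{-1/\delta}$.

For a descendant $v\in\cL_{b_i}$ of $u$, we have
\[
x_u\Big|\frac{x_v}{x_u}-\frac{x'_v}{x'_u}\Big|\le|x_v-x'_v|+|x_u-x'_u|\frac{x'_v}{x'_u}.
\]
Summing over $u$ and $v$ gives
\[
\sum_ux_u\Delta_{i,t}(u)\le\TV_{b_i}(x,x')+\TV_{b_{i+1}}(x,x')\le2\TV_{b_i}(x,x').
\]
We now apply Proposition~\ref{prop:stab} twice, comparing each of $x$ and $x'$ with the intermediate rule $(s_j(t-1),t)$. Define the nonnegative quantities
\begin{align*}
D_j(t)&=\Phi(s_j(t-1),t-1)-\Phi(s_j(t-1),t),\\
I_j(t)&=\Phi(s_j(t),t)-\Phi(s_j(t-1),t).
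\end{align*}
By \eqref{eq:height}, the relevant temperatures are at least $2^{i(1-\gamma)-1}$, so
\[
\TV_{b_i}(x,x')\le2^{1-i(1-\gamma)}\big(D_j(t)+I_j(t)\big).
\]
Substituting into \eqref{eq:step}, the cost of reaching $\cL_N$, given the grids, is at most $N+A+B$, where
\begin{align*}
A&=32e\sum_{i\ge0}2^{\gamma i}\sum_{t=1}^N\big(D_{j(i)}(t)+I_{j(i)}(t)\big),\\
B&=8\theta\sum_{i\ge0}2^i\sum_{t=1}^N\sum_u\Delta_{i,t}(u).
\end{align*}

\para{Step 4: The main term}
The score $\Phi(s_j(t),t)$ is nonnegative, vanishes at $t=0$, and has increments $I_j(t)-D_j(t)$. Hence $\sum_{t\le N}D_j(t)\le\sum_{t\le N}I_j(t)$.

We have $I_j(t)=0$ unless $t\in G_j$, in which case $I_j(t)=\Phi(t,t)-\Phi(t-2^j,t)$. Put $H_{h,t}=H_{t-h+1}(x^{t,t})$, which does not depend on the grids. Evaluating both objectives of Lemma~\ref{lem:var} at $x^{t,t}$ gives
\[
\Phi(t,t)-\Phi(t-2^j,t)\le\sum_{h\ge1}\big[\mu(h)-\mu(h-2^j)\big]H_{h,t}.
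\]
Since $\mu(h)/h$ is decreasing for $h>0$, the bracket is at most $h^{-\gamma}\min\{2^j,h\}$. Taking expectations over the grids,
\[
\E\,I_j(t)\le\sum_{h\ge1}h^{-\gamma}\min\{1,h2^{-j}\}\,H_{h,t}.
\]
For fixed $h\ge1$, we split the sum over blocks at $i=m$ and use $2^{\gamma m}=2$:
\begin{align*}
\sum_{i\ge0}2^{\gamma i}h^{-\gamma}\min\{1,h2^{-j(i)}\}
&\le2(m+1)+2\sum_{2^j\le h}\Big(\frac{2^j}{h}\Big)^{\gamma}+2\sum_{2^j>h}\Big(\frac h{2^j}\Big)^{1-\gamma}\\
&\le2(m+1)+\frac2{1-2^{-\gamma}}+\frac2{1-2^{\gamma-1}}\le6m+10.
\end{align*}
By \eqref{eq:chain}, $\sum_hH_{h,t}\le\ln|\cL_t|$. We conclude that
\[
\E A\le64e\,(6m+10)\sum_{t=1}^N\ln|\cL_t|.
\]

\para{Step 5: The remainder}
An \emph{$i$-epoch} is the set of steps for which $t-1\in[t_0,t_0+2^i)$, where $t_0\in G_i$. The boundaries of block $i$ are constant during an $i$-epoch.

We can have $\Delta_{i,t}(u)>0$ only if $t\in G_{j(i)}$ or a node of the snapshot layer dies at time $t$. This happens at most $w$ times per snapshot, and an $i$-epoch uses at most $2^m$ snapshots. There are at most $w$ nodes $u$, so an $i$-epoch contributes at most $2^mw^2$ to $\sum_t\sum_u\Delta_{i,t}(u)$.

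The epoch contributes nothing unless some node in layers $b_{i+1},\dots,b_i-1$ has two children alive at time $t_0$. Such a node lies between $2^i$ and $2^{i+2}-1$ layers above $\cL_{t_0}$, and its existence requires $t_0\ge1$. For each $t_0$ there are fewer than $w$ nodes with two alive children. So at most $2w$ values of $i$ are possible, and this set of values does not depend on the grids. Since $t_0\in G_i$ with probability $2^{-i}$,
\[
\E B\le8\theta\cdot2^mw^2\cdot2wN.
\]
Finally, $\theta=\exp(1-\ln^2w/8)$ and $2^m\le2\ln^3w$, so $\E B\le N$ for large $w$. Together with Step 4, this proves the theorem.\qed

\section{Proof of Proposition~\ref{prop:burst}}\label{app:lower}

We first work with an infinite sequence of bits at each level, and then show that few of them are needed. Put $K_0=1$ and $K_i=\lceil i/8\rceil$ for $i\ge1$.

\para{Step 1: The deletion processes}
We define a random process $\mathcal D_i$ that acts on the bits of levels $0,\dots,i$. It is an infinite sequence of \emph{steps}, each consisting of finitely many deletions.

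In its $r$-th step, $\mathcal D_0$ tosses a fair coin and deletes the points whose $r$-th bit equals the outcome.

For $i\ge1$, the process $\mathcal D_i$ runs in \emph{rounds} of $K_i^2$ steps. At the start of round $r$, the first $r-1$ bits of level $i$ have fixed values and the other bits of level $i$ are unconstrained. The lower bits are constrained by a partial run of $\mathcal D_{i-1}$, which is empty when $r=1$. The $r$-th bit of level $i$ divides the remaining points into two \emph{halves}. Each half receives a copy of this partial run, and the two copies are continued with independent randomness.

In each step of the round, a fair coin selects one half, and the next four steps of that half's run of $\mathcal D_{i-1}$ are applied to the points of that half. At the end of the last step, the half that was selected more often is deleted, with a fixed rule for ties. The run of the other half is passed on to round $r+1$.

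By induction, some point always remains, and a step of $\mathcal D_i$ has at most $5^i$ deletions.

\para{Step 2: The cost of a step}
We allow the agent to \emph{exit} at any moment by paying a fee, after which it pays nothing more.

\begin{lemma}\label{lem:fee}
Condition on any number of complete steps of $\mathcal D_i$, and place the agent at any remaining point. If the exit fee is at least $(q+2)2^i/3$, its expected cost over the next $q$ steps is at least $q2^i/3$.
\end{lemma}

\begin{proof}
For each $i$, the case $q=1$ implies the general case. If the agent exits, charge $2^i$ of its fee to the current step and $2^i/3$ to each later step. Every step then has conditional expected charge at least $2^i/3$.

We prove the case $q=1$ by induction on $i$. For $i=0$, the agent's point is deleted with probability $1/2$, and the agent then pays at least $1$.

For $i\ge1$, the coin selects the half containing the agent's starting point with probability $1/2$. Condition on this event. Exiting and changing a bit of level $i$ each cost at least $2^i$. Until one of these occurs, the agent's lower bits define an agent facing four steps of $\mathcal D_{i-1}$. We regard either event as an exit from that game with fee $2^i=(4+2)2^{i-1}/3$. By induction, the conditional expected cost is at least $4\cdot2^{i-1}/3$. Multiplying by $1/2$ gives the claim.
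\end{proof}

\para{Step 3: The number of bits used}
Define real numbers $n_i$ and integers $\rho_i$ by
\[
n_m=2^m,\qquad n_{i-1}=2n_i\Big(1-\frac1{4K_i}\Big),\qquad\rho_i=\lceil n_i/K_i^2\rceil.
\]
Then $2^m\le n_i\le4^m$ for all $i$. Call the first $\rho_l$ bits of each level $l$ \emph{available}. Let $p_i$ be the probability that a deletion in the first $\lfloor n_i\rfloor$ steps of $\mathcal D_i$ refers to an unavailable bit. Clearly $p_0=0$.

\begin{lemma}\label{lem:overflow}
We have $p_m\to0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
Fix $i\ge1$ and write $K=K_i$, $\rho=\rho_i$. The steps in question lie in the first $\rho$ rounds, so they refer only to available bits of level $i$.

Let $S_r$ be the absolute difference between the numbers of times the two halves are selected in round $r$. The $S_r$ are independent and lie in $[0,K^2]$. Since $\E S_r^2=K^2$ and $\E S_r^4\le3K^4$, H\"older's inequality gives $\E S_r\ge K/\sqrt3$. By Hoeffding's inequality,
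\begin{equation}\label{eq:lag}
\sum_{r\le\rho}S_r\ge\rho K/2
\end{equation}
except with probability at most $\exp(-\rho/(100K^2))$.

In round $r$, the surviving half advances by $2(K^2-S_r)$ steps of $\mathcal D_{i-1}$, and either half advances by at most $4K^2$. So, under \eqref{eq:lag}, the run held by either half at the end of any round $r\le\rho$ has length at most
\[
2\sum_{r'\le\rho}(K^2-S_{r'})+4K^2
\le2n_i\Big(1-\frac1{2K}\Big)+6K^2\le n_{i-1}.
\]
Here we used $\rho K^2\le n_i+K^2$, and $n_i\ge2^m\ge12K^3$ for large $m$.

Condition on the coins of level $i$. They determine the lengths of these $2\rho$ runs, and each run is distributed as an initial segment of $\mathcal D_{i-1}$. A union bound gives
\[
p_i\le\exp\big(-\rho_i/(100K_i^2)\big)+2\rho_ip_{i-1}.
\]
Since $K_i\le m$ and $2^m/m^2\le\rho_i\le4^m$, it follows that
\[
p_m\le m(2\cdot4^m)^m\exp\big(-2^m/(100m^4)\big)\to0.\qedhere
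\]
\end{proof}

\para{Step 4: The finite game}
Keep only the available bits. Run the first $2^m$ steps of $\mathcal D_m$, stopping just before any deletion that refers to an unavailable bit. This produces at most $2^m5^m=10^m$ deletions.

An agent for this finite game defines an agent for $\mathcal D_m$, which sets all unavailable bits to zero and exits for a fee of $4^m$ if the finite game stops early. Lemma~\ref{lem:fee}, with $i=m$ and $q=2^m$, shows that the original agent pays at least $4^m/3-p_m4^m$ in expectation. By Lemma~\ref{lem:overflow}, this is at least $4^m/4$ for large $m$.

It remains to verify \eqref{eq:budget}. For $l\ge1$ we have $1/(4K_l)\ge2/(l+7)$, and hence
\[
2^in_i=4^m\prod_{l=i+1}^m\Big(1-\frac1{4K_l}\Big)\le4^m\Big(\frac{i+8}{m+8}\Big)^2.
\]
Also $K_i\ge\max\{1,i/8\}\ge(i+8)/16$. Therefore
\[
\sum_{i=0}^m2^i\rho_i\le\sum_{i=0}^m\Big(\frac{2^in_i}{K_i^2}+2^i\Big)
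\le\frac{256(m+1)4^m}{(m+8)^2}+2^{m+1}\le257\cdot\frac{4^m}m
\]
for $m\ge3$. This completes the proof.\qed

\end{document}
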